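# Derivation of the Lenard–Balescu equation for Hamiltonian particle systems on closed hyperbolic manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider $N$ particles on a closed hyperbolic manifold, coupled through a smooth mean-field Hamiltonian. Only the initial data are random. First, we show that the empirical measure relaxes exponentially to within $N^{-1/2}$ of the homogeneous isotropic states, with a bound valid at all times. We then prove that on the collisional time scale $t=N\tau$ it follows the nonlinear Lenard–Balescu equation, dielectric function included, for arbitrarily large $\tau$. The coupling constant is small but independent of $N$, and the interaction is switched off for very slow and very fast particles. Without this cutoff, we obtain the Lenard–Balescu operator up to times $(N/\log N)^{1/2}$. The proofs use vector fields spanning an unstable distribution of the $N$-particle flow.

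## 1. Introduction

This paper concerns the long-time behaviour of classical particles with mean-field interaction, for which the model Hamiltonian is
$$\sum_{i=1}^N\frac{|v_i|^2}{2}+\frac{\epsilon}{N}\sum_{i<j}w(x_i,x_j).$$
On bounded time intervals, the empirical measure converges to a solution of the *Vlasov equation* [BH, Do], which is reversible. Lenard [Le] and Balescu [Ba] predicted that, over times of order $N$, the fluctuations of the force produce an irreversible evolution towards a Maxwellian. Deriving the resulting *Lenard–Balescu equation* from Hamiltonian dynamics is a long-standing open problem of kinetic theory. See [Sp, DS].

The difficulty is the length of the time interval. The standard mean-field estimates stop at times of order $\log N$, and this is sharp near unstable equilibria [HN]. Near stable homogeneous states, Caglioti and Rousset [CR] reached small powers of $N$. Duerinckx and Saint-Raymond [DS] obtained the Lenard–Balescu correction close to thermal equilibrium, on time scales below $N^{1/4}$. Duerinckx [Du] treated data away from equilibrium, also on short time scales. In these regimes the collisions have not yet changed the distribution at leading order. Duerinckx and Le Bihan [DB] reached $t\sim N$ for a tagged particle, in a truncated model of the BBGKY hierarchy.

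We approach the problem with an idea of A. Velozo Ruiz and R. Velozo Ruiz [VV]. To estimate derivatives of velocity averages on asymptotically hyperbolic surfaces, they commute the linear Vlasov equation with an unstable vector field, built from a Riccati equation, and then integrate by parts. We carry out such a construction for the Liouville equation of $N$ interacting particles, with bounds uniform in $N$ and in time. The resulting integration by parts formula replaces the hypothesis of molecular chaos.

In this way we derive the nonlinear Lenard–Balescu equation on closed hyperbolic manifolds, for interactions with a cutoff in speed. To our knowledge, this equation has not previously been derived on its own time scale from any deterministic Hamiltonian system. We do not settle the problem on the flat torus.

### 1.1. Particle systems on closed hyperbolic manifolds

#### 1.1.1. The geometric backgrounds

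Let $M$ be a closed connected manifold of dimension $n\ge2$ and curvature $-1$. We identify $T^*M$ with $TM$, write $z=(x,v)$, and call $r=|v|$ the *speed*. Fix $0<\alpha<\beta$ and set
$$\mathcal D=\{\alpha\le r\le\beta\}=SM\times[\alpha,\beta].$$
The mean of $\varphi$ over the shell $\{|v|=r\}$, for the Liouville measure, is written $\langle\varphi\rangle(r)$. We put $\mathcal C_0=\{\varphi\in C^\infty(\mathcal D):\langle\varphi\rangle=0\}$.

Let $(e_k)_{k\ge1}$ be a real basis of mean-zero eigenfunctions, $-\Delta e_k=\lambda_ke_k$, with $\lambda_k$ nondecreasing. We take it orthonormal for the normalised volume. Each $C^m$ norm of $e_k$ grows at most polynomially in $k$.

#### 1.1.2. The particle system

Let $w(x,y)=\sum_kw_ke_k(x)e_k(y)$, where $(w_k)$ is real and rapidly decreasing. Up to an additive constant, this includes the periodisation of every smooth compactly supported radial potential on $\mathbb H^n$. Given a real function $\chi\in C_c^\infty((\alpha,\beta))$, we consider the flow of
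$$H_N=\sum_{i=1}^N\frac{|v_i|^2}2+\frac\epsilon N\sum_{i<j}\chi(|v_i|)\chi(|v_j|)\,w(x_i,x_j).\tag{1.1}$$
It preserves $\mathcal D^N$. It solves Newton's equations as long as all the speeds lie in an open interval on which $\chi=1$.

The initial states are independent, with a common probability density
$$f_0=F_0(r)e^{\eta(x,v)},\qquad 0\le F_0\in C_c^\infty((\alpha,\beta)),\quad \eta\in C^\infty(\mathcal D).$$
The function $\eta$ need not be small. The empirical measures of the states and of the speeds are
$$\mu_t=\frac1N\sum_i\delta_{z_i(t)},\qquad \nu^N_t=\frac1N\sum_i\delta_{r_i(t)}.$$
We write $\mu(\varphi)=\int\varphi\,d\mu$, and $\|\cdot\|_p$ for the $L^p$ norm of a random variable.

Let $\{\Phi,\varphi\}$ be the derivative of $\varphi$ along the Hamiltonian vector field of $\Phi$, and put $\psi_k=\chi(r)e_k(x)$. We denote by $f_t$ the solution, with datum $f_0$, of the Vlasov equation
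$$\partial_tf+\Big\{\frac{r^2}2+\epsilon\sum_kw_kf_t(\psi_k)\psi_k,\ f\Big\}=0.$$

#### 1.1.3. The Lenard–Balescu equation

Let $\mathsf s_k$ be the spherical function with eigenvalue $\lambda_k$. It is the smooth even solution of $\mathsf s''+(n-1)\coth(s)\,\mathsf s'+\lambda_k\mathsf s=0$ with $\mathsf s(0)=1$. Set
$$c_k(t,r)=\chi(r)^2\mathsf s_k(rt)=\int_{\mathbb R}e^{i\omega t}\sigma_k(\omega,r)\,d\omega.$$
We shall see that $\sigma_k$ is smooth and nonnegative. With $E=r^2/2$, define
$$\partial_E=r^{-1}\partial_r,\qquad \operatorname{div}_Eh=r^{1-n}\partial_r(r^{n-2}h).$$
For a probability measure $\nu$ on $[\alpha,\beta]$, the *dielectric function* is
$$D_k(\omega)=1-\int_0^\infty e^{-i\omega s}\mathcal K_k(s)\,ds,\qquad \mathcal K_k(s)=\epsilon w_k\,\nu\big(\operatorname{div}_E\partial_tc_k(s,\cdot)\big).\tag{1.2}$$
The *collision kernel* is
$$\mathcal B_\nu(r,r')=\pi\epsilon^2\sum_kw_k^2\int_{\mathbb R}\frac{\omega^2\sigma_k(\omega,r)\sigma_k(\omega,r')}{|D_k(\omega)|^2}\,d\omega.\tag{1.3}$$
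A weakly continuous curve $\nu_\tau$ of probability measures solves the *Lenard–Balescu equation* if, for every smooth $g$,
$$\frac d{d\tau}\nu_\tau(g)=Q(\nu_\tau,g),\qquad Q(\nu,g)=\iint(\operatorname{div}_E-\operatorname{div}_{E'})\big(\mathcal B_\nu(r,r')\,\partial_Eg(r)\big)\,d\nu(r)\,d\nu(r').\tag{1.4}$$
For $\nu=F(r)r^{n-1}dr$, this reads
$$\partial_\tau F=\operatorname{div}_E\int\mathcal B_\nu(r,r')\,(\partial_E-\partial_{E'})\big(F(r)F(r')\big)\,r'^{\,n-1}dr'.\tag{1.5}$$
On a flat torus and without cutoff, $\sigma_k$ would be the mean of $\delta(\omega-k\cdot v)$ over the sphere $|v|=r$. Then (1.5) is the usual Lenard–Balescu equation for radial distributions.

### 1.2. The main results

Constants may depend on $M,\alpha,\beta,\chi,w,f_0$ and on orders of differentiation. They never depend on $N$, $t$, $p$ or $\epsilon$. We assume throughout that $0<\epsilon\le\epsilon_0$, where $\epsilon_0$ is a sufficiently small constant. The large integer $\ell$ and the small exponent $\gamma>0$ may change finitely many times.

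#### 1.2.1. Relaxation on the Vlasov time scale

**Theorem 1.1** (Phase mixing, uniformly in time). *There is $\kappa>0$ such that, for all $N\ge2$, $t\ge0$, $p\ge2$ and $\varphi\in C^\infty(\mathcal D)$,*
$$\big\|\mu_t(\varphi)-\nu^N_t(\langle\varphi\rangle)\big\|_p\lesssim\Big(\sqrt{p/N}+e^{-\kappa t/2}\Big)\|\varphi\|_{C^\ell}.\tag{1.6}$$
*Moreover, there is a probability measure $\nu_*$ with bounded density such that*
$$|f_t(\varphi)-\nu_*(\langle\varphi\rangle)|\lesssim e^{-\kappa t/2}\|\varphi\|_{C^\ell}.\tag{1.7}$$

If $\eta=0$, then $f_t=f_0$ and $\nu_*$ is the initial law of the speed.

#### 1.2.2. Relaxation on the collisional time scale

**Theorem 1.2** (Lenard–Balescu limit). *Equation (1.4) has a unique global solution with $\nu_0=\nu_*$. For all $N\ge2$, $t\ge0$ and $\varphi\in C^\infty(\mathcal D)$,*
$$\big\|\mu_t(\varphi)-\nu_{t/N}(\langle\varphi\rangle)\big\|_2\lesssim\Big(e^{-\kappa t/2}+e^{Ct/N}N^{-\gamma}\Big)\|\varphi\|_{C^\ell}.\tag{1.8}$$

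**Corollary 1.3** (Thermalisation). *Suppose that $w\ne0$ and that $\mathcal I=\{\chi\ne0\}$ is an interval containing $\operatorname{supp}F_0$. Let $t_N/N\to\infty$ and $t_N=o(N\log N)$. Then $\mu_{t_N}$ converges weakly, in probability, to the probability measure with density proportional to $e^{-b|v|^2/2}\mathbf 1_{\mathcal I}(|v|)$. The number $b\in\mathbb R$ is fixed by requiring the mean kinetic energy to be $\nu_*(E)$.*

**Remark.**

(a) The coupling does not tend to zero, so the dielectric function is retained to all orders in $\epsilon$. The data may be inhomogeneous and far from any Maxwellian.

(b) The particles are exchangeable and the limit is deterministic. Hence (1.8) gives propagation of chaos at each time $t=N\tau$ with $\tau>0$.

(c) The cutoff is a real restriction. Hyperbolicity degenerates at $v=0$, and for this reason the exponential estimates of [VV, CHR] assume that the data vanish near the zero section. A condition on the data is not expected to suffice here, since the speeds diffuse over times of order $N$. The cutoff may equal one on any prescribed compact range of positive speeds, but $\epsilon_0$ depends on that range.

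#### 1.2.3. Newton's equations without cutoff

**Theorem 1.4** (The collision operator without cutoff). *Replace $\chi$ by $1$ in (1.1)–(1.4), and let $f_0=F_0(r)$, with law of the speed $\nu_*$. For small $\epsilon$ and every $g\in C_c^\infty((0,\infty))$,*
$$N\frac d{dt}\mathbb E\,g(|v_1(t)|)=Q(\nu_*,g)+O_g(N^{-\gamma}),$$
*uniformly for $C\log N\le t\le(N/\log N)^{1/2}$.*

#### 1.2.4. Previous results for interacting chaotic systems

The closest work is that of Dolgopyat and Liverani [DL]. They couple a fixed number of geodesic flows in negative curvature and let the coupling tend to zero. The energies then converge to a diffusion process. They need no cutoff in speed, but collective screening is absent from their regime.

Chaubet, Han-Kwan and Rivière [CHR] proved exponential relaxation for small solutions of the Vlasov equation, with smooth interaction, on Anosov manifolds. Estimate (1.7) is the analogue of their theorem for (1.1), and we do not regard it as new. Bounds uniform in the number of units were obtained by Tanzi [Ta] for coupled expanding maps. For the well-posedness of the Euclidean Lenard–Balescu equation, see [DW].

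### 1.3. Ingredients of the proof

We correct the unstable vector fields $A_I$ of the free flow to vector fields $U_I$, whose span is preserved by the interacting flow. The correction solves a Riccati equation, as in [VV]. The main estimate concerns the divergence of $U_I$ with respect to the law of the system. Apart from a decaying initial term, it is bounded by $\epsilon$ times the recent fluctuations of $\mu_t$. Integration by parts along $U_I$ bounds these fluctuations in turn, and Theorem 1.1 follows.

The time derivative of $\nu^N_t$ is quadratic in the fluctuations, so only their covariance is needed, and only to leading order. On a short logarithmic time window, the fluctuations solve a linear Volterra equation with a freely transported source. A second integration by parts shows that this source has the covariance it would have for independent particles.

Several ingredients have precedents.

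- Regularity along unstable leaves replaces independence in Dolgopyat's method of standard pairs [Dol].
- The unstable divergence appears in Ruelle's work on linear response [Ru].
- Our moment argument is in the style of Stein's method [Ch].
- The final algebra is the classical computation of the collision term from fluctuations [LP].

### 1.4. Outline of the paper

- **Section 2.** We collect the properties of the free flow.
- **Section 3.** We construct the fields $U_I$ and prove the integration by parts formula.
- **Section 4.** We prove Theorem 1.1.
- **Section 5.** We prove Theorems 1.2 and 1.4.
- **Appendix A.** We study equation (1.4) and prove Corollary 1.3.

## 2. Preliminaries: Jacobi fields and horospherical averages

### 2.1. Commuting vector fields for the geodesic flow

Let $P$ be the orthonormal frame bundle of $M$. Keeping the first vector of a frame defines a principal $O(n-1)$-bundle $P\to SM$. We equip $\mathcal P=P\times[\alpha,\beta]$ with the volume $r^{n-1}dr\,dP$. Functions on $\mathcal D$ are identified with invariant functions on $\mathcal P$, and $\langle\cdot\rangle$ also denotes the mean over $P$.

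Let $X$ and $H_a$, $2\le a\le n$, be the horizontal lifts of the vectors of the frame. Let $V_a$ rotate the first vector towards the $a$-th one, and let $V_{ab}$ be the rotations fixing the first vector. These fields form a global frame of $P$ with constant structure coefficients, and their flows preserve $dP$. The Jacobi equation takes the form
$$[X,V_a]=-H_a,\qquad [X,H_a]=-V_a,\qquad [X,V_{ab}]=0.$$
The free flow $\phi_t$ is generated by $rX$. The fields $A_a=H_a+V_a$ and $S_a=H_a-V_a$ satisfy
$$[rX,A_a]=-rA_a,\qquad[rX,S_a]=rS_a,\qquad[rX,\partial_r]=-X,\qquad[A_a,A_b]=0.\tag{2.1}$$
The group $O(n-1)$ acts on $(A_a)$ as on a vector. For functions $\zeta=(\zeta^a)$, we write $A\cdot\zeta=\sum_aA_a\zeta^a$.

We call the fields $A_a$ *unstable*, and the fields $S_a,X,V_{ab},\alpha\partial_r$ *centre-stable*. Together they form a frame of $\mathcal P$. Denoting centre-stable fields by $Y$, we set
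$$\|\varphi\|_{cs}=\|\varphi\|_{C^0}+\max_Y\|Y\varphi\|_{C^0}.$$
For a test function $\varphi$, write $\varphi_t=\varphi\circ\phi_t$. By (2.1), we have $S_a\varphi_t=e^{-rt}(S_a\varphi)_t$ and $\partial_r\varphi_t=(\partial_r\varphi+tX\varphi)_t$. Hence, for $t\ge0$,
$$|Y_1\cdots Y_m\varphi_t|\lesssim(1+t)^m\|\varphi\|_{C^m},\qquad\|\varphi_t\|_{C^m}\lesssim e^{Ct}\|\varphi\|_{C^m}.\tag{2.2}$$

### 2.2. Mixing and the dielectric function

The geodesic flow on $SM$ has exponential decay of correlations for $C^1$ observables [Li]. Since $r\ge\alpha$, we can fix $0<\kappa\le\alpha/4$ such that
$$|\langle\varphi_t\,\tilde\varphi\rangle|\lesssim e^{-5\kappa|t|}\|\varphi\|_{C^1}\|\tilde\varphi\|_{C^1}\qquad(\varphi\in\mathcal C_0,\ \tilde\varphi\in C^1(\mathcal P)).\tag{2.3}$$
Here a non-invariant $\tilde\varphi$ is first averaged over $O(n-1)$.

The mean of the lift of $e_k$ over a sphere of radius $s$ in $\mathbb H^n$ is $\mathsf s_k(s)$ times its value at the centre. Therefore
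$$\langle(\psi_k)_t\,\psi_l\rangle=\delta_{kl}\,c_k(t,r).\tag{2.4}$$
Applying (2.3) to $X^me_k$ and $e_k$ gives
$$|\partial_t^i\partial_r^jc_k(t,r)|\lesssim k^Ce^{-2\kappa|t|}.\tag{2.5}$$
Thus $\sigma_k$ is smooth, and it is even, analytic and rapidly decreasing in $\omega$, with bounds polynomial in $k$. It is nonnegative by Bochner's theorem.

By (2.5), we have $|\mathcal K_k(s)|\le C\epsilon e^{-2\kappa s}$ for every $k$ and every probability measure $\nu$. For small $\epsilon$ it follows that $\frac12\le|D_k|\le\frac32$. The resolvent $R_k=\sum_{m\ge0}\mathcal K_k^{*m}$, a measure on $[0,\infty)$, then satisfies
$$R_k(ds)=\delta_0+\tilde R_k(s)\,ds,\qquad|\tilde R_k(s)|\le e^{-\kappa s},\qquad\int e^{-i\omega s}R_k(ds)=\frac1{D_k(\omega)}.\tag{2.6}$$

**Lemma 2.1.** *For smooth $\Phi,\varphi$ on $\mathcal D$ and smooth $g=g(r)$,*
$$\{\Phi,g\}=-g'X\Phi,\qquad\langle\{\Phi,\varphi\}\rangle=\operatorname{div}_E\langle\Phi\,rX\varphi\rangle.$$

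*Proof.* The first identity follows from $\{\Phi,E\}=-\{E,\Phi\}=-rX\Phi$. For $g$ compactly supported in $(\alpha,\beta)$, invariance of the Liouville measure gives
$$\int g\{\Phi,\varphi\}=\int g'\varphi\,X\Phi=-\int g'\,\Phi\,X\varphi.$$
An integration by parts in $r$ gives the second identity. ∎

### 2.3. Averages along unstable horospheres

Let $e^{y\cdot A}$ be the time-one flow of $\sum y^aA_a$. For $h\in C_c^\infty(\mathbb R^{n-1})$ and $0<\delta\le1$, set
$$\mathcal A_{h,\delta}\varphi=\int h(y)\,\varphi\circ e^{\delta y\cdot A}\,dy.$$
The next lemma is a version, with derivatives, of the classical equidistribution of expanding horospheres.

**Lemma 2.2.** *Fix $h$. For every $m$ there is $m'$ such that, for $\varphi\in\mathcal C_0$, $t\ge0$ and $0<\delta\le1$,*
$$\|\mathcal A_{h,\delta}\varphi_t\|_{cs}\lesssim(1+t)\|\varphi\|_{C^1},\qquad\|\mathcal A_{h,\delta}\varphi_t\|_{C^m}\lesssim\delta^{-m'}e^{-\kappa t}\|\varphi\|_{C^{m'}}.$$

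*Proof.* For a frame field $Z$, we have $Z(\varphi\circ e^{y\cdot A})=(Z^{(y)}\varphi)\circ e^{y\cdot A}$, where $Z^{(y)}=\exp(-\operatorname{ad}_{y\cdot A})Z$. The coefficients of $Z^{(y)}$ in the frame are polynomials in $y$. Its unstable part can be integrated by parts, because
$$(A_a\varphi)\circ e^{\delta y\cdot A}=\delta^{-1}\partial_{y^a}(\varphi\circ e^{\delta y\cdot A}).$$
Hence
$$Z\mathcal A_{h,\delta}\varphi=\sum_Y\mathcal A_{h_Y,\delta}Y\varphi+\delta^{-1}\mathcal A_{\tilde h,\delta}\varphi,$$
with $h_Y,\tilde h$ bounded in $C_c^\infty$ uniformly in $\delta$. If $Z$ is centre-stable, the unstable coefficients of $Z^{(y)}$ vanish at $y=0$, so $\tilde h=O(\delta)$. With (2.2), this proves the first estimate.

Put $u=\mathcal A_{h,\delta}\varphi_t$. Iterating the identity gives $\|u\|_{C^j}\lesssim\delta^{-j}(1+t)^j\|\varphi\|_{C^j}$ for every $j$. The adjoint of $\mathcal A_{h,\delta}$ is an operator of the same form, bounded on $C^1$. By (2.3),
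$$\langle u^2\rangle=\langle\varphi_t\,\mathcal A_{h,\delta}^*u\rangle\lesssim e^{-5\kappa t}\|\varphi\|_{C^1}\|u\|_{C^1}.$$
The second estimate follows from $\|u\|_{C^m}\lesssim\|u\|_{L^2}^{1/2}\|u\|_{C^j}^{1/2}$, valid for large $j$. ∎

From now on, $h$ is a fixed radial function of integral one. Then $\mathcal A_{h,\delta}$ preserves $\mathcal C_0$. The fundamental theorem of calculus gives
$$\varphi=\mathcal A_{h,\delta}\varphi+A\cdot\zeta_\delta[\varphi],\qquad\zeta^a_\delta[\varphi]=-\delta\int_0^1\mathcal A_{y^ah,\,s\delta}\varphi\,ds.\tag{2.7}$$
Since $X^{(y)}=X-y\cdot A$, we also have
$$\mathcal A_{h,1}X\varphi=X\mathcal A_{h,1}\varphi+\sum_aA_a\mathcal A_{y^ah,1}\varphi.\tag{2.8}$$

## 3. Commuting vector fields for the $N$-particle flow

### 3.1. The Jacobi equation

Put $\rho_k(t)=\mu_t(\psi_k)$. Hamilton's equations give
$$\frac d{dt}\varphi(z_i)=\big(rX\varphi+\{\Phi_t,\varphi\}\big)(z_i),\qquad\Phi_t=\epsilon\sum_kw_k\Big(\rho_k(t)\psi_k-\frac{\psi_k^2}{2N}\Big).\tag{3.1}$$
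Let $\Xi_k$ be the lift to $\mathcal P$, without $V_{ab}$ components, of the Hamiltonian vector field of $\psi_k$. It is $O(n-1)$-invariant and covers a divergence-free field, so it is divergence-free. The particle flow lifts to the volume-preserving flow on $\mathcal P^N$ with transport operator
$$\mathcal T=\partial_t+\sum_ir_iX(z_i)+\frac\epsilon N\sum_{i\ne j}\sum_kw_k\psi_k(z_j)\,\Xi_k(z_i).$$
We choose the initial frames independently and uniformly over $z_i(0)$. This does not change the law of the particles.

Let $(Z_K)$ be the product frame of $\mathcal P^N$. Its unstable members are written $A_I$, with $I=(i,a)$. Define matrices $L$ and $B$ by
$$[\mathcal T,Z_K]=-\sum_{K'}(L+B)_{K'K}Z_{K'},$$
where $L$ is the contribution of the free flow. Lower-case indices label the blocks belonging to the particles, and $|\cdot|$ is the Euclidean norm of a block. The superscripts $u$ and $c$ indicate unstable and centre-stable components.

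By (2.1), $L=L^u\oplus L^c$ is block diagonal and affine in the speeds, with
$$L^u_{ii}=r_i\,\mathrm{Id},\qquad y\cdot L^c_{ii}y\le\tfrac\alpha2|y|^2.\tag{3.2}$$
If $C_k$ is the matrix of $Z\mapsto[Z,\Xi_k]$ on the frame of $\mathcal P$, then
$$B_{ji}=\frac\epsilon N\sum_kw_k\,\Xi_k(z_j)\otimes d\psi_k(z_i)\quad(j\ne i),\qquad B_{ii}=\frac\epsilon N\sum_{j\ne i}\sum_kw_k\psi_k(z_j)C_k(z_i).\tag{3.3}$$

We measure blocks with the weights
$$d_{ij}=N^{1-\#\{i,j\}},\qquad d_{ijl}=N^{1-\#\{i,j,l\}}.$$
Separating coinciding indices, one checks that $d_{ij}d_{jl}\le d_{ijl}$ and
$$\sum_jd_{ij}\le2,\quad\sum_ld_{ijl}\le3d_{ij},\quad\sum_md_{im}d_{mj}\le3d_{ij},\quad\sum_md_{im}d_{mjl}\le4d_{ijl}.\tag{3.4}$$
For every frame field $Z$ acting on the $l$-th particle, (3.3) gives
$$|B_{ji}|\lesssim\epsilon d_{ij},\qquad|ZB_{ji}|\lesssim\epsilon d_{ijl}.\tag{3.5}$$

### 3.2. The Riccati equation

**Proposition 3.1.** *There are smooth vector fields $U_I=A_I+\sum_Kq_{KI}Z_K$ on $\mathcal P^N$, defined for all $t\ge0$, with the following properties. The sum runs over centre-stable indices, $q=0$ at $t=0$, and*
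$$[\mathcal T,U_I]=-\sum_J\Lambda_{JI}U_J,\qquad\Lambda=L^u+B^{uu}+B^{uc}q.\tag{3.6}$$
*Moreover,*
$$|q_{ji}|+|(\Lambda-L^u)_{ji}|\lesssim\epsilon d_{ij},\qquad|U_{(l,b)}q_{ji}|\lesssim\epsilon d_{ijl}.\tag{3.7}$$

*Proof.* The unstable components of the commutation relation hold by the definition of $\Lambda$. The centre-stable components hold if and only if
$$\mathcal Tq=L^cq-qL^u+B^{cu}+B^{cc}q-qB^{uu}-qB^{uc}q.\tag{3.8}$$
We solve this equation along each trajectory, starting from $q=0$. As long as $|q_{ji}|\le d_{ij}$ for all $i,j$, the bounds (3.2), (3.4) and (3.5) give
$$\mathcal T|q_{ji}|\le-\tfrac\alpha2|q_{ji}|+C\epsilon d_{ij}.$$
For small $\epsilon$, the solution is therefore global and satisfies the first bound in (3.7). It is smooth by smooth dependence on the data.

Let $J=(l,b)$. We now have $|U_Jr_j|\lesssim\epsilon d_{jl}$ and $|U_JB_{ji}|\lesssim\epsilon d_{ijl}$. By (3.6),
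$$\mathcal T(U_Jq)=U_J(\mathcal Tq)-r_lU_Jq-\sum_{J'}(\Lambda-L^u)_{J'J}U_{J'}q.$$
Insert (3.8), and let $\mathsf m$ be the maximum of $|U_{(l,b)}q_{ji}|/d_{ijl}$ over all indices. There are three kinds of terms.

- The terms $L^cU_Jq-(U_Jq)L^u-r_lU_Jq$ damp each block at a rate at least $\alpha$.
- The terms in which $U_J$ falls on $L$ or $B$ are $O(\epsilon d_{ijl})$.
- The remaining terms are $O(\epsilon\,\mathsf m\,d_{ijl})$, by (3.4).

Thus $\mathcal T\mathsf m\le-(\alpha-C\epsilon)\mathsf m+C\epsilon$ almost everywhere along each trajectory. Since $\mathsf m(0)=0$, we obtain $\mathsf m\lesssim\epsilon$. ∎

Regarding $\mu(\varphi)=N^{-1}\sum_j\varphi(z_j)$ as a function on $\mathcal P^N$, we deduce that
$$U_{(i,a)}\,\mu(\varphi)=\frac1N(A_a\varphi)(z_i)+O\Big(\frac{\|\varphi\|_{cs}}N\Big).\tag{3.9}$$

### 3.3. Integration by parts

Let $\Xi_k^a$ be the $A_a$ component of $\Xi_k$, and put $\tilde\psi_k=\sum_aA_a\Xi_k^a$. This function is $O(n-1)$-invariant. Its mean over $P$ vanishes, because the flow of $A_a$ preserves $dP$. Hence $\tilde\psi_k\in\mathcal C_0$, and also $\psi_k\in\mathcal C_0$. For a large fixed $C_0$, define
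$$\mathcal F_t=\frac1N+\sum_kk^{C_0}|w_k|\big(|\mu_t(\psi_k)|+|\mu_t(\tilde\psi_k)|\big),\qquad\mathcal G_t=e^{-\kappa t}+\epsilon\int_0^te^{-\kappa(t-s)}\mathcal F_s\,ds.$$
By (3.1) and (3.3),
$$\|\Phi_t\|_{C^1}\lesssim\epsilon\mathcal F_t,\qquad|B_{ji}|\lesssim\epsilon\Big(\mathcal F_t\delta_{ij}+\frac1N\Big),\qquad\Big|\sum_JA_JB_{JK}\Big|\lesssim\epsilon\mathcal F_t.\tag{3.10}$$
To check the last bound, suppose that $Z_K$ acts on the $l$-th particle. The terms with $J=(l,a)$ differentiate only the factor $C_k(z_l)$ in (3.3), so they are $O(\epsilon\mathcal F_t)$. The other terms add up to
$$\epsilon\sum_kw_k\Big(\mu_t(\tilde\psi_k)-\frac{\tilde\psi_k(z_l)}N\Big)(Z_K\psi_k)(z_l),$$
which is also $O(\epsilon\mathcal F_t)$.

In the next two statements, functions on $\mathcal P^N$ are evaluated at the state of the system at time $t$.

**Proposition 3.2.** *There are functions $\theta_I$ such that $\mathbb E[U_IG]=-\mathbb E[\theta_IG]$ for every $t\ge0$ and every $G\in C^\infty(\mathcal P^N)$. Along every trajectory,*
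$$\max_I|\theta_I|+\max_i|q_{ii}|\lesssim\mathcal G_t.$$

*Proof.* The law of the system has density $\mathbf Fe^{\boldsymbol\eta}$. Here $\mathcal T\mathbf F=\mathcal T\boldsymbol\eta=0$, and the initial values are a multiple of $\prod F_0(r_i)$ and $\sum\eta(z_i)$. By (3.6), the functions $U_I\mathbf F$ solve a homogeneous linear system along the trajectories. They vanish initially, so $U_I\mathbf F=0$.

The density vanishes near the boundary of $\mathcal P^N$, since speeds outside $\operatorname{supp}\chi$ are constant. The formula therefore holds with
$$\theta_I=\operatorname{div}U_I+U_I\boldsymbol\eta,$$
which is bounded at $t=0$. Take the divergence of (3.6), and also apply (3.6) to $\boldsymbol\eta$. As the flow preserves volume, we obtain
$$\mathcal T\theta_I=-\sum_J\Lambda_{JI}\theta_J-\sum_JU_J\Lambda_{JI}.\tag{3.11}$$

Put $\bar q=\max_i|q_{ii}|$. By (3.7) and (3.10), the diagonal blocks of the terms containing $B$ in (3.8) are $O(\epsilon\mathcal F_t)$. Hence
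$$\bar q(t)\lesssim\epsilon\int_0^te^{-\alpha(t-s)/2}\mathcal F_s\,ds.\tag{3.12}$$

It remains to estimate the source in (3.11). Write $U_I=\sum_Ky_{KI}Z_K$, summing over all frame indices, so that $\sum_K|y_{KI}|\lesssim1$. For $I=(i,a)$,
$$\sum_JU_J\Lambda_{JI}=U_Ir_i+\sum_K\Big(\sum_JU_JB_{JK}\Big)y_{KI}+\sum_{J,K}B_{JK}\,U_Jy_{KI}.$$
The first term is $O(\bar q)$. In the second, suppose that $Z_K$ acts on the $l$-th particle. Then (3.4), (3.5) and (3.10) give
$$\Big|\sum_JU_JB_{JK}\Big|\lesssim\epsilon\mathcal F_t+\sum_{j,m}\Big(\bar q\,\delta_{jm}+\frac\epsilon N\Big)\epsilon d_{jlm}\lesssim\epsilon\mathcal F_t+\bar q.$$
By (3.7) and (3.10), the third term is bounded by a constant times
$$\sum_{j,l}\epsilon\Big(\mathcal F_t\delta_{jl}+\frac1N\Big)d_{ijl}\lesssim\epsilon\mathcal F_t.$$
Consequently, $\bar\theta=\max_I|\theta_I|$ satisfies $\mathcal T\bar\theta\le-\frac\alpha2\bar\theta+C(\epsilon\mathcal F_t+\bar q)$. We integrate this inequality, using (3.12) and $\kappa\le\alpha/4$. ∎

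**Corollary 3.3.** *Let $\zeta=(\zeta^a)$ be smooth on $\mathcal P$, and let $G\in C^\infty(\mathcal P^N)$. Then*
$$\Big|\mathbb E[\mu_t(A\cdot\zeta)\,G]+\frac1N\sum_{i,a}\mathbb E[\zeta^a(z_i)\,U_{(i,a)}G]\Big|\lesssim\|\zeta\|_{cs}\,\mathbb E[\mathcal G_t|G|].\tag{3.13}$$
*For every even integer $p\ge2$,*
$$\|\mu_t(A\cdot\zeta)\|_p\lesssim\|\zeta\|_{C^2}\Big(\sqrt{p/N}+\|\mathcal G_t\|_p\Big).\tag{3.14}$$

*Proof.* We have $U_{(i,a)}\zeta^a(z_i)=(A_a\zeta^a)(z_i)+O(|q_{ii}|\,\|\zeta\|_{cs})$. Applying Proposition 3.2 to $\zeta^a(z_i)G$ and summing gives (3.13).

Put $W=\mu_t(A\cdot\zeta)$ and take $G=W^{p-1}$. By (3.9), $|U_IW|\lesssim\|\zeta\|_{C^2}/N$. Hölder's inequality gives
$$\|W\|_p^p\lesssim\frac pN\|\zeta\|_{C^2}^2\|W\|_p^{p-2}+\|\zeta\|_{C^2}\|\mathcal G_t\|_p\|W\|_p^{p-1},$$
which implies (3.14). ∎

## 4. Relaxation on the Vlasov time scale

*Proof of the estimate (1.6).* We may assume that $\varphi\in\mathcal C_0$ and that $p$ is an even integer. Put
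$$\varphi^s=\mathcal A_{h,1}\varphi_s,\qquad\zeta^{s,a}=r\mathcal A_{y^ah,1}\varphi_s.$$
By (2.8), we have $\partial_s\varphi^s=rX\varphi^s+A\cdot\zeta^s$. Lemma 2.2 gives $\|\varphi^s\|_{C^2}+\|\zeta^s\|_{C^2}\lesssim e^{-\kappa s}\|\varphi\|_{C^\ell}$.

Differentiate $\mu_{t-s}(\varphi^s)$ in $s$ using (3.1), and apply (2.7) with $\delta=1$. This yields
$$\mu_t(\varphi)=\mu_t(A\cdot\zeta_1[\varphi])+\mu_0(\varphi^t)+\int_0^t\mu_{t-s}\big(\{\Phi_{t-s},\varphi^s\}-A\cdot\zeta^s\big)\,ds.\tag{4.1}$$
Set
$$\varrho(t)=\sqrt{p/N}+e^{-\kappa t/2},\qquad\mathcal N=\sup_{t\ge0}\frac{\|\mathcal F_t\|_p}{\varrho(t)}.$$
The number $\mathcal N$ is finite, since $\mathcal F_t$ is bounded and $\varrho\ge N^{-1/2}$. We have $\int_0^te^{-\kappa s}\varrho(t-s)\,ds\lesssim\varrho(t)$, and hence $\|\mathcal G_t\|_p\lesssim(1+\epsilon\mathcal N)\varrho(t)$. Inserting (3.10) and (3.14) into (4.1), we get
$$\|\mu_t(\varphi)\|_p\lesssim(1+\epsilon\mathcal N)\,\varrho(t)\,\|\varphi\|_{C^\ell}.$$
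Apply this to $\psi_k$ and $\tilde\psi_k$, and sum over $k$. We obtain $\mathcal N\le C(1+\epsilon\mathcal N)$, so $\mathcal N\lesssim1$ for small $\epsilon$. ∎

The proof also gives
$$\|\mathcal F_t\|_p+\|\mathcal G_t\|_p\lesssim\sqrt{p/N}+e^{-\kappa t/2}.\tag{4.2}$$

*Proof of the estimate (1.7).* For $g=g(r)$, put $\mathcal J_k(t)=\mu_t(g'X\psi_k)$. By (3.1) and Lemma 2.1,
$$\frac d{dt}\nu^N_t(g)=-\epsilon\sum_kw_k\,\rho_k(t)\mathcal J_k(t)+\frac\epsilon{2N}\sum_kw_k\,\mu_t\big(g'X(\psi_k^2)\big).\tag{4.3}$$
All the test functions on the right belong to $\mathcal C_0$. Estimate (1.6) with $p=4$ gives
$$\Big\|\frac d{dt}\nu^N_t(g)\Big\|_2\lesssim\Big(\frac1N+e^{-\kappa t}\Big)\|g\|_{C^\ell}.\tag{4.4}$$
We also use the classical mean-field estimate [BH, Do],
$$\|\mu_t(\varphi)-f_t(\varphi)\|_2\lesssim e^{Ct}N^{-1/2}\|\varphi\|_{C^1}.\tag{4.5}$$
It follows from Grönwall's inequality, by comparing the particles with the independent Vlasov characteristics issued from the same points.

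Integrate (4.4) in time and let $N\to\infty$. This gives $|f_t(g)-f_{t'}(g)|\lesssim e^{-\kappa t}\|g\|_{C^\ell}$ for $t'\ge t$. The law of the speed under $f_t$ therefore converges to a probability measure $\nu_*$. Its density is bounded, because $\|f_t\|_{L^\infty}$ is conserved. Finally, letting $N\to\infty$ in (1.6) controls $f_t(\varphi-\langle\varphi\rangle)$. ∎

## 5. Relaxation on the collisional time scale

Let $T=c\log N$. We fix $c>0$ so small that each of the finitely many factors $e^{CT}$ below is at most $N^{1/4}$. For $t\ge\kappa^{-1}\log N$ and $p\le4$, the time-dependent factor in (1.6) and (4.2) is $O(N^{-1/2})$.

We call a smooth function $\Gamma(r_1,\dots,r_N)$ *slow* if $|\Gamma|\le1$ and $|\partial_{r_i}\Gamma|\le1/N$ for every $i$. By (3.7), such a function satisfies $|U_I\Gamma|\lesssim1/N$.

### 5.1. Covariance of freely transported fluctuations

**Proposition 5.1.** *Let $t\ge\kappa^{-1}\log N$ and $s,\tilde s\in[0,3T]$. Let $\varphi,\tilde\varphi\in\mathcal C_0$ have $C^\ell$ norms at most one, and put*
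$$\xi=\sqrt N\mu_t(\varphi_s),\qquad\tilde\xi=\sqrt N\mu_t(\tilde\varphi_{\tilde s}).$$
*Then $\|\xi\|_2\lesssim1$. For every slow $\Gamma$, evaluated at time $t$,*
$$\Big|\mathbb E\Big[\Gamma\Big(\xi\tilde\xi-\nu^N_t(\langle\varphi_s\tilde\varphi_{\tilde s}\rangle)\Big)\Big]\Big|\lesssim(1+\tilde s)e^{-\gamma s}+N^{-1/4}.\tag{5.1}$$

*Proof.* Let $m$ be the order required in (1.6), and let $m'$ be given by Lemma 2.2. Apply (2.7) to $\varphi_s$ with $\delta=e^{-\kappa s/(2m')}$. By Lemma 2.2 and (2.2), we obtain $\varphi_s=u+A\cdot\zeta$, with $u\in\mathcal C_0$ and
$$\|u\|_{C^m}+\|\zeta\|_{cs}\lesssim e^{-\gamma s},\qquad\|\zeta\|_{C^m}\lesssim e^{CT}.$$
By (1.6), the contribution of $u$ to $\mathbb E[\Gamma\xi\tilde\xi]$ is $O(e^{-\gamma s}\|\tilde\xi\|_2)$.

For the other contribution, use (3.13) with $G=\Gamma\mu(\tilde\varphi_{\tilde s})$. By (2.2) and (3.9),
$$U_{(i,a)}G=\frac\Gamma N(A_a\tilde\varphi_{\tilde s})(z_i)+O\Big(\frac{1+\tilde s}N\Big).$$
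Since $\|\mathcal G_t\|_2\lesssim N^{-1/2}$, we obtain
$$\mathbb E[\Gamma\xi\tilde\xi]=-\mathbb E\Big[\Gamma\,\mu_t\Big(\sum_a\zeta^aA_a\tilde\varphi_{\tilde s}\Big)\Big]+O\big(e^{-\gamma s}(1+\tilde s+\|\tilde\xi\|_2)\big).$$
The function $\sum_a\zeta^aA_a\tilde\varphi_{\tilde s}$ is $O(n-1)$-invariant, and its $C^m$ norm is $O(e^{CT})$. By (1.6), we may replace it by its shell mean with an error $O(N^{-1/4})$. Integration by parts on $P$ gives
$$-\Big\langle\sum_a\zeta^aA_a\tilde\varphi_{\tilde s}\Big\rangle=\langle(\varphi_s-u)\tilde\varphi_{\tilde s}\rangle=\langle\varphi_s\tilde\varphi_{\tilde s}\rangle+O(e^{-\gamma s}).$$
This proves (5.1) with the additional error $O(e^{-\gamma s}\|\tilde\xi\|_2)$.

Taking $\Gamma=1$ and $(\tilde\varphi,\tilde s)=(\varphi,s)$ gives $\|\xi\|_2^2\lesssim1+\|\xi\|_2$, so $\|\xi\|_2\lesssim1$. The same bound holds for $\tilde\xi$, and the additional error is absorbed. ∎

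### 5.2. The collision operator

Put $t_1=\kappa^{-1}\log N+3T$.

**Proposition 5.2.** *For $t\ge t_1$, smooth $g$, and slow $\Gamma$ evaluated at time $t$,*
$$\Big|\mathbb E\Big[\Gamma\Big(N\frac d{dt}\nu^N_t(g)-Q(\nu^N_t,g)\Big)\Big]\Big|\lesssim N^{-\gamma}\|g\|_{C^\ell}.$$

*Proof.* Assume that $\|g\|_{C^\ell}\le1$. Put $t_0=t-3T$ and $\nu=\nu^N_{t_0}$. The objects $\mathcal K_k$, $R_k$ and $D_k$ below are formed with this random measure.

**Step 1: freezing the speeds.** By Lemma 2.1 and (3.10), we have $|\dot r_i|\lesssim\epsilon\mathcal F_t$. Thus
$$\Big\|\max_i\sup_{t_0\le t'\le t}|r_i(t')-r_i(t_0)|\Big\|_4\lesssim TN^{-1/2}.\tag{5.2}$$
The function $Q(\nu^N,g)$ is a bounded multiple of a slow function, and $N\frac d{dt}\nu^N_t(g)$ is bounded in $L^2$ by (4.4). We may therefore evaluate $\Gamma$ and $Q$ at time $t_0$.

After multiplication by $N$, the last term of (4.3) is $O(N^{-1/2})$ in $L^2$. As $(w_k)$ is rapidly decreasing, it remains to compute each $\mathbb E[\Gamma N\rho_k(t)\mathcal J_k(t)]$ with an error $O(k^CN^{-\gamma})$.

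**Step 2: the Volterra equation.** For $0\le s\le3T$, equation (3.1) gives
$$\mu_{t_0+s}(\varphi)=\mu_{t_0}(\varphi_s)+\int_0^s\mu_{t_0+s-u}(\{\Phi_{t_0+s-u},\varphi_u\})\,du.$$
For $t'\in[t_0,t]$, the estimates (1.6), (2.2) and (5.2) imply
$$\|\rho_l(t')\|_4\lesssim l^CN^{-1/2},\qquad\big\|\mu_{t'}(\{\psi_l,\varphi_u\})-\nu(\langle\{\psi_l,\varphi_u\}\rangle)\big\|_4\lesssim l^Ce^{CT}N^{-1/2}\|\varphi\|_{C^\ell}.$$
Hence, up to an error $O(e^{CT}N^{-1}\|\varphi\|_{C^\ell})$ in $L^2$,
$$\mu_{t_0+s}(\varphi)=\mu_{t_0}(\varphi_s)+\epsilon\sum_lw_l\int_0^s\nu(\langle\{\psi_l,\varphi_u\}\rangle)\,\rho_l(t_0+s-u)\,du.$$
We apply this to $\psi_k$ and to $g'X\psi_k=\partial_Eg\cdot rX\psi_k$. By Lemma 2.1 and (2.4), only $l=k$ contributes. Define
$$\xi(s)=\sqrt N\mu_{t_0}((\psi_k)_s),\qquad\xi^g=\sqrt N\mu_{t_0}((g'X\psi_k)_{3T}),$$
$$\mathcal K^g_k(s)=\epsilon w_k\,\nu\big(\operatorname{div}_E(\partial_Eg\;\partial_t^2c_k(s,\cdot))\big).$$
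Write $\approx$ for equality up to an error $O(k^CN^{-\gamma})$ in $L^2$. Then
$$\sqrt N\rho_k(t_0+s)\approx\xi(s)+\int_0^s\mathcal K_k(u)\sqrt N\rho_k(t_0+s-u)\,du,$$
$$\sqrt N\mathcal J_k(t)\approx\xi^g+\int_0^{3T}\mathcal K_k^g(s)\sqrt N\rho_k(t-s)\,ds.$$
We solve the first equation with the resolvent (2.6). The kernels obey deterministic exponential bounds, and $\|\xi(s)\|_2+\|\xi^g\|_2\lesssim k^C$ by Proposition 5.1. The integrals can thus be truncated at $T$:
$$\sqrt N\rho_k(t-s)\approx\int_{[0,T]}\xi(3T-s-u)\,R_k(du)\qquad(0\le s\le T),$$
$$\sqrt N\mathcal J_k(t)\approx\xi^g+\int_0^T\mathcal K^g_k(s)\int_{[0,T]}\xi(3T-s-u')\,R_k(du')\,ds.\tag{5.3}$$

**Step 3: the covariance.** Multiply these two expressions, taking $s=0$ in the first. Every transport time that appears lies in $[T,3T]$.

The coefficients are products of $\Gamma$ with values of $\tilde R_k$ and $\mathcal K_k^g$. Each is $O(k^C)$ times a slow function. Indeed, $\mathcal K_k$ and $\mathcal K^g_k$ are empirical averages of smooth functions, and
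$$\partial_{r_i}\tilde R_k=R_k*R_k*\partial_{r_i}\mathcal K_k.$$
Proposition 5.1 at time $t_0$ therefore allows the following replacements under the expectation:
$$\xi(s)\xi(\tilde s)\ \to\ \nu(c_k(s-\tilde s,\cdot)),\qquad\xi^g\xi(3T-u)\ \to\ \nu(\partial_Eg\;\partial_tc_k(u,\cdot)).$$
Integrating the errors costs only a power of $T$. We then extend the integrals to $[0,\infty)$, using the exponential bounds again. This gives
$$\mathbb E[\Gamma N\rho_k(t)\mathcal J_k(t)]=\mathbb E[\Gamma(\mathsf A_k+\mathsf B_k)]+O(k^CN^{-\gamma}),$$
where
$$\mathsf A_k=\int\nu(\partial_Eg\;\partial_tc_k(u,\cdot))\,R_k(du),$$
$$\mathsf B_k=\int_0^\infty\mathcal K^g_k(s)\iint\nu(c_k(s+u'-u,\cdot))\,R_k(du)R_k(du')\,ds.$$

**Step 4: identification of the limit.** Since $c_k$ is even in time,
$$\int_0^\infty\sin(\omega s)\,\partial_tc_k\,ds=-\pi\omega\sigma_k,\qquad\int_0^\infty\cos(\omega s)\,\partial_t^2c_k\,ds=-\pi\omega^2\sigma_k.$$
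In particular, $\operatorname{Im}D_k=-\pi\epsilon w_k\,\omega\,\nu(\operatorname{div}_E\sigma_k)$. Using (2.6) and taking real parts, we find
$$\mathsf A_k=\int\frac{i\omega\,\nu(\sigma_k\partial_Eg)}{\overline{D_k}}\,d\omega=\pi\epsilon w_k\int\frac{\omega^2}{|D_k|^2}\,\nu(\sigma_k\partial_Eg)\,\nu(\operatorname{div}_E\sigma_k)\,d\omega,$$
$$\mathsf B_k=\int\frac{\nu(\sigma_k)}{|D_k|^2}\int_0^\infty\cos(\omega s)\,\mathcal K_k^g(s)\,ds\,d\omega=-\pi\epsilon w_k\int\frac{\omega^2}{|D_k|^2}\,\nu(\operatorname{div}_E(\sigma_k\partial_Eg))\,\nu(\sigma_k)\,d\omega.$$
By (1.3) and (1.4), we have $-\epsilon\sum_kw_k(\mathsf A_k+\mathsf B_k)=Q(\nu,g)$. In view of (4.3), the proposition follows. ∎

### 5.3. Convergence to the Lenard–Balescu equation

We regard $[\alpha,\beta]$ as a subset of the circle $\mathbb R/2\beta\mathbb Z$, with the norm $\|g\|_{H^m}^2=\|g\|_{L^2}^2+\|g^{(m)}\|_{L^2}^2$. In the real trigonometric basis $(g_l)_{l\ge1}$, the dual norm is
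$$\|\lambda\|_{-m}^2=\sum_l\varpi_l\,\lambda(g_l)^2,\qquad\varpi_l\simeq l^{-2m}.$$
Lemma A.1 provides the unique global solution $\nu_\tau$. For $m\ge3$ and all probability measures $\nu,\tilde\nu$, it also gives
$$\sum_l\varpi_l\,(\nu-\tilde\nu)(g_l)\,\big(Q(\nu,g_l)-Q(\tilde\nu,g_l)\big)\le C\|\nu-\tilde\nu\|_{-m}^2.\tag{5.4}$$

*Proof of Theorem 1.2.* Fix $m\ge\ell+3$, where $\ell$ is the largest order used so far. Put
$$y(\tau)=\mathbb E\|\nu^N_{N\tau}-\nu_\tau\|_{-m}^2.$$
Use (4.5) and (1.7) at time $T$, and (4.4) on $[T,t_1]$. We get $\|\nu^N_{t_1}(g)-\nu_*(g)\|_2\lesssim N^{-\gamma}\|g\|_{C^\ell}$. Also, $|\nu_\tau(g)-\nu_*(g)|\lesssim\tau\|g\|_{C^2}$. Hence $y(t_1/N)\lesssim N^{-\gamma}$.

For $\tau\ge t_1/N$ and $t=N\tau$,
$$y'(\tau)=2\sum_l\varpi_l\,\mathbb E\Big[(\nu^N_t-\nu_\tau)(g_l)\Big(N\frac d{dt}\nu^N_t(g_l)-Q(\nu_\tau,g_l)\Big)\Big].$$
The first factor in the expectation is $O(l)$ times a slow function. By Proposition 5.2, we may replace $N\frac d{dt}\nu^N_t(g_l)$ by $Q(\nu^N_t,g_l)$. The total error is bounded by $CN^{-\gamma}\sum_ll^{\ell+1-2m}$. Then (5.4) gives $y'\le Cy+CN^{-\gamma}$, so
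$$y(\tau)\lesssim e^{C\tau}N^{-\gamma}.\tag{5.5}$$
Together with (1.6), this proves (1.8) for $t\ge t_1$. For $t<t_1$, we use in addition (4.4) on $[t,t_1]$. ∎

### 5.4. Newton's equations without cutoff

*Proof of Theorem 1.4.* Choose $d>0$ and a cutoff $\chi$ equal to one on the $2d$-neighbourhood of $\operatorname{supp}F_0$. For the cutoff system, let $\mathcal R$ be the largest change of any speed up to time $t_2=(N/\log N)^{1/2}$. By (4.2), with $p=4\log N$,
$$\|\mathcal R\|_p\lesssim\epsilon\int_0^{t_2}\|\mathcal F_s\|_p\,ds\lesssim\epsilon\Big(1+t_2\sqrt{p/N}\Big)\lesssim\epsilon.$$
For small $\epsilon$, Markov's inequality gives $\mathbb P(\mathcal R>d)\le e^{-p}=N^{-4}$. Outside this event, the systems with and without cutoff coincide on $[0,t_2]$. In both systems $N\frac d{dt}\nu^N_t(g)=O_g(N)$, so the exceptional event contributes $O_g(N^{-3})$.

For the cutoff system and $t_1\le t\le t_2$, exchangeability and Proposition 5.2 with $\Gamma=1$ give
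$$N\frac d{dt}\mathbb E\,g(r_1(t))=\mathbb E\,Q(\nu^N_t,g)+O_g(N^{-\gamma}).$$
By Appendix A, $Q(\cdot,g)$ is Lipschitz for $\|\cdot\|_{-m}$. Thus (5.5) and $t/N\lesssim N^{-1/2}$ allow us to replace $\nu^N_t$ by $\nu_*$. Finally, $Q(\nu_*,g)$ does not depend on the cutoff, since $\chi=1$ near the support of $\nu_*$. ∎

## Appendix A. Well-posedness and long-time behaviour of the kinetic equation

We can write $Q(\nu,g)=\nu(\mathcal L_\nu g)$, where
$$\mathcal L_\nu g=a_\nu g''+b_\nu g',\qquad a_\nu(r)=r^{-2}\int\mathcal B_\nu(r,r')\,d\nu(r')\ge0.$$
The coefficients $a_\nu,b_\nu$ vanish where $\chi$ does. By Section 2.2, they are bounded in every $C^j$, uniformly over probability measures. They depend on $\nu$ through integrals of smooth functions, and $|D_k|\ge\frac12$. Hence, for each $m$,
$$\|a_\nu-a_{\tilde\nu}\|_{C^0}+\|b_\nu-b_{\tilde\nu}\|_{C^0}\lesssim\|\nu-\tilde\nu\|_{-m}.\tag{A.1}$$

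**Lemma A.1.** *Inequality (5.4) holds for $m\ge3$. For every initial probability measure, (1.4) has a unique global solution, which depends continuously on the datum for the weak topology.*

*Proof.* Leibniz' rule and integration by parts on the circle give
$$(\mathcal L_\nu g,g)_{H^m}=-\int a_\nu|g^{(m+1)}|^2+O(\|g\|_{H^m}^2).\tag{A.2}$$
Let $\lambda,\tilde\lambda$ be probability measures, and let $g=\sum_l\varpi_l(\lambda-\tilde\lambda)(g_l)\,g_l$ represent their difference in $H^m$. Then $g\in H^{2m-1}\subset H^{m+2}$ and $\|g\|_{C^2}\lesssim\|g\|_{H^m}=\|\lambda-\tilde\lambda\|_{-m}$. By (A.1) and (A.2),
$$\begin{aligned}\lambda(\mathcal L_\nu g)-\tilde\lambda(\mathcal L_{\tilde\nu}g)&=(\mathcal L_\nu g,g)_{H^m}+\tilde\lambda\big((\mathcal L_\nu-\mathcal L_{\tilde\nu})g\big)\\&\le C\|\lambda-\tilde\lambda\|_{-m}^2+C\|\nu-\tilde\nu\|_{-m}^2.\end{aligned}\tag{A.3}$$
Taking $(\lambda,\tilde\lambda)=(\nu,\tilde\nu)$ proves (5.4). Uniqueness and continuous dependence follow from Grönwall's inequality.

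For existence, take a continuous curve $\nu_\tau$. Let $\lambda_\tau$ be the law of the diffusion with generator $\mathcal L_{\nu_\tau}$ and the prescribed initial law. This diffusion is well defined, because the square root of a nonnegative $C^2$ function on the circle is Lipschitz. By (A.3), the map $\nu\mapsto\lambda$ is a contraction on a time interval whose length does not depend on the datum. Iterating gives a global solution. ∎

*Proof of Corollary 1.3.* By Theorem 1.2, it suffices to identify the limit of $\nu_\tau$ as $\tau\to\infty$. These measures are carried by $\overline{\mathcal I}$. The energy $\nu_\tau(E)$ is constant, since $\mathcal B_\nu$ is symmetric.

Consider first a datum with a smooth positive density on $[\alpha,\beta]$. The density $F$ remains smooth, by the analogue of (A.2) for the adjoint of $\mathcal L_\nu$. It remains positive by the maximum principle. Equation (1.5) gives
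$$\frac d{d\tau}\int F\log F\;r^{n-1}dr=-\frac12\iint\mathcal B_\nu\,\big(\partial_E\log F(r)-\partial_{E'}\log F(r')\big)^2d\nu(r)\,d\nu(r').\tag{A.4}$$
For $r\in\mathcal I$, the function $\sigma_k(\cdot,r)$ is nonnegative, analytic and not identically zero. It is therefore positive almost everywhere. So $\mathcal B_\nu$ has a positive lower bound on each compact subset of $\mathcal I^2$, uniformly in $\nu$.

For $\Psi\in C_c^\infty(\mathcal I^2)$, put
$$\Theta_\Psi(\nu)=\iint(\operatorname{div}_E-\operatorname{div}_{E'})\Psi\;d\nu\,d\nu.$$
By (A.4) and the Cauchy–Schwarz inequality, the initial entropy controls both the entropy at later times and $\int_0^\infty\Theta_\Psi(\nu_\tau)^2d\tau$. Approximate $\nu_*$ by smooth, positive, uniformly bounded densities. By Lemma A.1 and lower semicontinuity, both bounds pass to the solution with datum $\nu_*$.

The function $\tau\mapsto\Theta_\Psi(\nu_\tau)$ is Lipschitz and square integrable, so it tends to zero. Every weak limit point of $\nu_\tau$ has finite entropy, hence a density $F_\infty$, and
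$$(\partial_E-\partial_{E'})(F_\infty\otimes F_\infty)=0\quad\text{in distributions on }\mathcal I^2.$$
Testing in the second variable gives $\partial_EF_\infty=-bF_\infty$ on $\mathcal I$ for some constant $b$. The mean energy of the normalised density $e^{-bE}\mathbf 1_{\mathcal I}$ is strictly decreasing in $b$. Conservation of energy therefore determines the limit point uniquely. ∎
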